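\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{claim}[subsection]{Claim}

\def\BA{{\mathbb{A}}}
\def\BC{{\mathbb{C}}}
\def\BR{{\mathbb{R}}}
\def\BZ{{\mathbb{Z}}}
\def\CE{{\mathcal{E}}}
\def\CF{{\mathcal{F}}}
\def\CG{{\mathcal{G}}}
\def\CH{{\mathcal{H}}}
\def\CM{{\mathcal{M}}}
\def\CN{{\mathcal{N}}}
\def\CO{{\mathcal{O}}}
\def\CP{{\mathcal{P}}}
\def\CS{{\mathcal{S}}}
\def\CT{{\mathcal{T}}}
\def\CU{{\mathcal{U}}}
\def\CV{{\mathcal{V}}}
\def\CW{{\mathcal{W}}}
\def\fsl{{\mathfrak{sl}}}
\def\fm{{\mathfrak{m}}}
\def\fx{{\mathfrak{x}}}
\def\fy{{\mathfrak{y}}}
\def\fL{{\mathfrak{L}}}
\def\sH{{\mathsf{H}}}
\def\se{{\mathsf{e}}}
\def\sj{{\mathsf{j}}}
\def\e{\varepsilon}
\def\db{\bar{\partial}}
\def\BPS{{\mathrm{BPS}}}
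\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Refined BPS positivity for framed sheaves]{\large{\textbf{Refined BPS positivity for framed sheaves}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We construct finite-dimensional representations of $SL_2 \times SL_2$ from the local cohomology of Uhlenbeck spaces, and show that their characters compute the plethystic logarithm of the $K$--theoretic Nekrasov partition function. This proves the conjecture that the refined BPS numbers of five-dimensional $SU(r)$ gauge theory are non-negative integers. The result holds in every rank, for Chern-Simons level $\kappa$ and $f$ fundamental flavors with $|\kappa| + \frac f2 < r$.
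\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Let $\CM_d$ be the moduli space of rank $r \geq 2$ framed sheaves on the plane with $c_2 = d$. The deformed $W$--algebra acts on the equivariant $K$--theory of these spaces (\cite{W}), and Negu\c{t} proposed an extension of this action to parabolic sheaves in \cite{Par}. For gauge theory, the purpose of such actions is to understand the partition function of Nekrasov (\cite{Nek, NY}), which the $q$--deformed AGT correspondence identifies with a conformal block:
\begin{equation}
\label{eqn:z}
Z = \sum_{d=0}^\infty \left( (-1)^k q_R^r z \right)^d \chi \left( \CM_d, (\det \CV)^k \otimes \bigotimes_{i=1}^f \sum_{s=0}^d (-m_i)^s \wedge^s \CV \right)
\end{equation}
Here $\CV$ is the tautological bundle, $f$ is the number of flavors, and $\kappa = k + \frac f2$ is the Chern-Simons level. The equivariant parameters are $q_1 = q_Rq_L$ and $q_2 = q_Rq_L^{-1}$ for the plane, and $u_1,...,u_r$ for the framing (see Subsection \ref{sub:adhm}). Throughout the paper, we assume that $|\kappa| + \frac f2 < r$, that is:
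\begin{equation}
\label{eqn:range}
-r < k \leq k+f < r
\end{equation}

\noindent M-theory predicts a property of $Z$ which is apparent neither from localization nor from the $W$--algebra. Expand \eqref{eqn:z} in the region $|u_1| \ll ... \ll |u_r|$, and write $Q^\beta$ for the monomials in $z,u_a,m_i$. Following \cite{GV}, Hollowood, Iqbal and Vafa (\cite{HIV}) argued that $Z$ counts BPS particles in five dimensions, so that:
\begin{equation}
\label{eqn:gv}
Z = \Exp \left[ \frac {q_R}{(1-q_1)(1-q_2)} \sum_{\beta, j_L, j_R} (-1)^{2j_L+2j_R} N^\beta_{j_L,j_R} \chi_{j_L}(q_L) \chi_{j_R}(q_R) Q^\beta \right]
\end{equation}
where $\Exp$ is the plethystic exponential and $\chi_j(q) = q^{2j} + q^{2j-2} + ... + q^{-2j}$. The \textbf{refined BPS number} $N^\beta_{j_L,j_R}$ should be the multiplicity of the spin $(j_L,j_R)$ representation of the rotation group $SU(2) \times SU(2)$. Hence these numbers are conjectured to be non-negative integers (Section 2.3 of \cite{AK}, see also \cite{CKK, IKV}). We prove this conjecture. \\

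\begin{theorem}
\label{thm:main}

For all $r \geq 2$ and all $k,f$ as in \eqref{eqn:range}, there exist finite-dimensional representations:
$$
SL_2 \times SL_2 \curvearrowright \BPS_\beta
$$
defined in \eqref{eqn:bps}, whose multiplicities $N^\beta_{j_L,j_R}$ satisfy \eqref{eqn:gv}. In particular, the refined BPS numbers are non-negative integers, and only finitely many of them are non-zero for each $\beta$. \\

\end{theorem}

\noindent For example, if $r=2$ and $k=f=0$, then $Q^\beta = z (u_1/u_2)^{s+1}$ carries the representation of spin $(0,s+\frac 12)$. One cannot allow equality in the outer inequalities of \eqref{eqn:range}: if $r=k=2$ and $f=0$, the coefficient of $zu_1u_2$ in the sum \eqref{eqn:gv} would have to be $-q_R$, which is not a virtual character. \\

\noindent The series $Z$ is also a refined count of curves in a toric Calabi-Yau threefold (\cite{Ar, IKV, NO}), and earlier work approaches \eqref{eqn:gv} from that side. Integrality in the unrefined limit $q_R = 1$ was proved in \cite{Ko}. The papers \cite{HST, MT} propose to define BPS numbers by perverse filtrations on moduli spaces of one-dimensional sheaves, after which the difficulty is to compare them with curve counts. For this comparison, see \cite{KPS} on local $\mathbb{P}^2$ and \cite{Z} on local del Pezzo surfaces; among the series \eqref{eqn:z}, these geometries only concern $r=2$. We do not know of a previous proof of positivity for any $r \geq 3$. \\

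\noindent Our proof makes no use of the threefold. The expansion of $Z$ is the character of a space $\bigoplus_d \CH_d$, the local cohomology of the Uhlenbeck spaces along an attracting set. This is a coherent version of the hyperbolic restriction which is used in \cite{BFN} to prove AGT. The moment map $\eta$ of the framing torus acts locally nilpotently on $\CH_d$. Writing gr for the associated graded of its monodromy filtration, we will construct an isomorphism:
\begin{equation}
\label{eqn:fock}
\bigoplus_{d=0}^\infty \gr \CH_d \cong \Sym \Big( \sH \otimes \bigoplus_\beta \BPS_\beta \Big), \qquad \sH = H^1_{(y)}(\BC[x,y])
\end{equation}
The left $SL_2$ comes from the plane, and $\eta$ is the raising operator of the right $SL_2$. \\

\noindent Section \ref{sec:lefschetz} contains the linear algebra we need. Section \ref{sec:moduli} proves finiteness properties of $\CH_d$ by means of perverse coherent sheaves (\cite{AB}; see \cite{D} for symplectic singularities and \cite{Kp} for exactness of local cohomology along half-dimensional subvarieties). Section \ref{sec:hr} proves Hodge-Riemann relations for $\CH_d$. It uses the Dirac operator which describes dyons in the physics literature (\cite{MRV, SY}), together with the linear growth argument of \cite{Hi}. Section \ref{sec:bps} splits off the BPS spaces in the manner of \cite{dCM}, and deduces \eqref{eqn:fock} from the factorization property of \cite{BFG}; the use of factorization to produce plethystic exponentials is modeled on Section 5.3 of \cite{O}. The hyperk\"ahler metric is essential to our argument, so we only treat the trivial parabolic structure, and prove nothing about the other moduli spaces of \cite{Par}. \\

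\section{Polarized Lefschetz modules}
\label{sec:lefschetz}

\subsection{} A \textbf{Lefschetz module} is a complex vector space $F = \bigoplus_{w \in \BZ} F_w$, graded by ``weight" and possibly infinite-dimensional, with a non-degenerate sesquilinear form that pairs $F_w$ with $F_{-w}$ and satisfies:
$$
(v',v) = (-1)^w \overline{(v,v')} \qquad \text{for } v \in F_w
$$
An operator $L$ is called skew if $(Lv,v') = -(v,Lv')$. \\

\begin{definition}

A skew operator $L$ of weight $2$ \textbf{polarizes} $F$ if, for all $w \geq 0$, the map $L^w : F_{-w} \rightarrow F_w$ is bijective and:
$$
(L^w v, v) > 0
$$
for every non-zero $v \in F_{-w}$ which is primitive, i.e. such that $L^{w+1}v = 0$. \\

\end{definition}

\noindent A nilpotent endomorphism $\eta$ of an object $F$ in an abelian category has a monodromy filtration. We index its associated graded $\gr F = \bigoplus_\ell \gr^\ell F$ by the ``level" $\ell$, so that $\eta$ induces maps $\gr^\ell \rightarrow \gr^{\ell+2}$ and isomorphisms $\eta^\ell : \gr^{-\ell} \cong \gr^\ell$. This filtration is preserved by all operators which commute with $\eta$, and it is compatible with exact functors and with tensor products of complex vector spaces. We have:
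$$
\gr F = \bigoplus_{\ell \geq 0} \left( P^\ell \oplus \eta P^\ell \oplus ... \oplus \eta^\ell P^\ell \right), \qquad P^\ell = \text{Ker} \left( \eta^{\ell+1} : \gr^{-\ell} \rightarrow \gr^{\ell+2} \right)
$$
If $\eta$ is a skew operator of weight 2 on a Lefschetz module, we give $P^\ell$ the form $(\eta^\ell v,v')$ and the ``shifted weight" $w+\ell$. The following is a standard consequence of asymptotic Hodge theory. \\

\begin{proposition}
\label{prop:descent}

Let $\eta,\nu$ be commuting skew operators of weight $2$ on a finite-dimensional Lefschetz module $F$. If $\eta+\e\nu$ polarizes $F$ for all $0 < \e \leq \e_0$, then $\nu$ polarizes every $P^\ell$. \\

\end{proposition}

\begin{proof} We use the equivalence between nilpotent orbits and polarized mixed Hodge structures (Theorem 6.16 of \cite{S}, and (3.12)--(3.13) of \cite{CKS}). It states that $\exp(tN)\mathsf{F}$ is a Hodge structure of weight $n$ polarized by $\mathsf{S}$ for all $\text{Im } t \gg 0$ if and only if $\mathsf{F}$ induces Hodge structures of weight $n+\ell$ on the primitive parts of the monodromy filtration of $N$, polarized by $\mathsf{S}(\cdot,N^\ell \cdot)$. Here $N$ is real, nilpotent, skew, and lowers $\mathsf{F}$ by at most one step. If the mixed Hodge structure is split over $\BR$, one may take any $\text{Im } t > 0$. \\

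\noindent We may assume that all weights of $F$ have the parity of a fixed integer $n$. Regard $F$ as a real vector space with $\mathsf{S}(v,v') = \text{Re}(v',v)$, and define $\mathsf{F}$ by giving $F_w$ the Hodge type $(\frac {n-w}2, \frac {n-w}2)$. By hypothesis:
$$
\exp(t_1 \eta) \exp(t_2(\eta+\e_0\nu)) \mathsf{F}
$$
is a polarized Hodge structure for all $t_1,t_2$ in the upper half plane. Apply the equivalence in the variable $t_1$: we find that $\exp(t_2\e_0\nu) \mathsf{F}$ is a polarized Hodge structure of weight $n+\ell$ on $P^\ell$. Now apply it to $P^\ell$ in the variable $t_2$. The space $P^\ell$ is a direct sum of homogeneous Jordan blocks for $\nu$. A pure Hodge structure whose Hodge filtration is real has type $(p,p)$, so each block is centered at shifted weight 0. The polarization statement is then the required positivity.

\end{proof}

\subsection{} The next result is the way in which rotations of the plane enter our proof. \\

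\begin{proposition}
\label{prop:rotation}

Suppose $L$ polarizes $F$, and $L',K$ are skew operators of weights $2$ and $0$, respectively, such that:
$$
[L,L'] = 0, \qquad [K,L] = L', \qquad [K,L'] = -L
$$
If $w>0$ and $T \subset F_w$ is a finite-dimensional subspace which is preserved by $K$ and annihilated by $L$ and $L'$, then $T = 0$. \\

\end{proposition}

\begin{proof} Let $s$ be a formal real variable and $D_s = (L+sL')^w : F_{-w}[[s]] \rightarrow F_w[[s]]$. Consider the following Hermitian forms on $T$:
$$
b_s(v,v') = (v, D_s^{-1}v')
$$
Write $\langle u,u' \rangle = (L^wu,u')$ for the inner product on primitive vectors of weight $-w$. For $v \in T$, the vector $u = D_0^{-1}v$ is primitive, so $b_0$ is positive definite. We will compute $(\log \det b_s)''$ at $s=0$ in two ways. \\

\noindent If $s = \tan t$, then $L+sL' = (\cos t)^{-1} e^{tK}Le^{-tK}$. Therefore, we have $b_s(v,v') = (\cos t)^w b_0(e^{-tK}v,e^{-tK}v')$, and so:
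\begin{equation}
\label{eqn:concave}
(\log \det b_s)''|_{s=0} = - w \dim T
\end{equation}
On the other hand, write $L'u = p + Lu^*$, where $p$ is primitive of weight $2-w$ (and $p=0$ if $w=1$). Since $L^wL'u = L'v = 0$, the vector $u^*$ is primitive. We have $D_0'u = wL^wu^*$, which gives:
\begin{align*}
b_0'(v,v') &= -w \langle u^*,u' \rangle \\
b_0''(v,v) &= 2(D_0'u, D_0^{-1}D_0'u) - (D_0''u,u) \\
&= 2w^2 \langle u^*,u^* \rangle + w(w-1) \left[ (L^{w-2}p,p) - \langle u^*,u^* \rangle \right] \geq w^2 \langle u^*,u^* \rangle
\end{align*}
If $\{v_i\}$ is an orthonormal basis for $b_0$, then Bessel's inequality implies:
$$
(\log \det b_s)''|_{s=0} = \sum_i b_0''(v_i,v_i) - w^2 \sum_{i,i'} |\langle u_i^*,u_{i'} \rangle|^2 \geq 0
$$
Comparing with \eqref{eqn:concave}, we conclude that $T=0$.

\end{proof}

\section{Moduli spaces of framed sheaves}
\label{sec:moduli}

\subsection{} \label{sub:adhm} Let $V = \BC^d$, and consider the vector space of quadruples:
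$$
(X,Y,A,B) \in M_d = \End(V)^{\oplus 2} \oplus \Hom(\BC^r,V) \oplus \Hom(V,\BC^r)
$$
with the map $\mu = [X,Y]+AB$, which is flat (\cite{CB}). Let $M_d^\circ$ be the open subset where $\text{Im }A$ generates $V$ under $X$ and $Y$. Then (\cite{Nak}):
$$
\CM_d = (\mu^{-1}(0) \cap M_d^\circ)/GL_d
$$
is a smooth symplectic variety of dimension $2rd$. It has a projective birational map to the Uhlenbeck space $\CU_d = \Spec R_d$, where $R_d = \BC[\mu^{-1}(0)]^{GL_d}$. The ring $R_d$ is generated by the traces of words in $X,Y$, and the entries of $B \cdot \text{word} \cdot A$. Let:
$$
E_d = (\det V)^k \otimes (\wedge^\bullet V)^{\otimes f}, \qquad \qquad C_d = \left( \BC[\mu^{-1}(0)] \otimes E_d \right)^{GL_d}
$$
and let $\CE$ be the vector bundle on $\CM_d$ associated to $E_d$. We define $C_d^\vee$ in the same way from $E_d^\vee$. These modules carry the following gradings: \\

\begin{itemize}
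\item the \textbf{weight}, recorded by $q_R$, which is 1 on all entries of $X,Y,A,B$;
\item the \textbf{charge}, recorded by $q_L$, which is $1,-1,0,0$ on the entries of $X,Y,A,B$. It comes from the action of $SL_2$ on the pair $(X,Y)$;
\item the grading $\beta$, recorded by $z^d$, by $u_a$ on the $a$--th column of $A$, by $u_a^{-1}$ on the $a$--th row of $B$, and by $m_i^s$ on the $i$--th copy of $\wedge^s V$;
\item the \textbf{parity}, given by the action of $-1 \in GL_d$ on $E_d$. \\
\end{itemize}

\begin{proposition}
\label{prop:vanishing}

We have $R\Gamma(\CM_d,\CE) = C_d$, $R\Gamma(\CM_d,\CE^\vee) = C_d^\vee$ and $R\Gamma(\CM_d,\CO) = R_d$. \\

\end{proposition}

\begin{proof} Let $W$ be a representation of $GL_d$. Teleman's theorem (\cite{T}, see also the introduction of \cite{HL}) states that $R\Gamma(M_d,W \otimes \CO)^{GL_d} = R\Gamma(M_d^\circ,W \otimes \CO)^{GL_d}$, provided that the cocharacter of each unstable stratum has smaller weights on $W$, in absolute value, than on the determinant of the normal bundle of the stratum. \\

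\noindent The strata are indexed by the codimension $c \geq 1$ of the subspace $V'$ generated by $\text{Im }A$, and the cocharacter rescales a complement $V''$. The normal bundle has class $\Hom(V',V'') + \Hom(\BC^r,V'')$, so its determinant has weight $c(d-c)+cr$. The weights on $\wedge^\bullet \End(V)$ are at most $c(d-c)$ in absolute value, and those on $E_d$, $E_d^\vee$, $\BC$ are less than $cr$ by \eqref{eqn:range}. Hence the theorem applies to all terms in the Koszul resolution of $\mu^{-1}(0)$, tensored with any of these three representations.

\end{proof}

\subsection{} \label{sub:attracting} We have $M_d = \BA^2 \times M$, where $M = \{\tr X = \tr Y = 0\}$. Until Subsection \ref{sub:factorization}, we fix $d \geq 1$ and write $\CM,\CU,R,C,C^\vee$ for the objects obtained from $M$. Thus $C_d = \BC[x,y] \otimes C$, and:
$$
\dim \CM = 2n, \qquad \text{where} \quad n = rd-1
$$
Let $\omega$ be the symplectic form and $\Omega = \omega^n$. By Proposition \ref{prop:vanishing} and Grothendieck duality, $R$ is Gorenstein with canonical module $R\Omega$, and the dual of $C$ is $\mathbb{D} C = C^\vee \Omega [2n]$. The space $M$ has a quaternionic structure:
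$$
j(X,Y,A,B) = (Y^\dagger,-X^\dagger,B^\dagger,-A^\dagger)
$$
which commutes with $U(d)$, $U(r)$ and $SU(2)$. The formula $\sigma(\phi) = \overline{\phi \circ j^{-1}}$ defines antilinear bijections $R \rightarrow R$ and $C \rightarrow C^\vee$. They preserve the weight, and invert $q_L,u_a,m_i$. \\

\noindent Fix integers $\xi_1 > ... > \xi_r$, which determine a cocharacter $\xi$ of the framing torus, and declare $u_a$ to have \textbf{height} $\xi_a$. A homogeneous function is called negative if it has negative height, or if it has height 0 and negative charge. Among the generators of $R$ listed above, choose a finite generating set which is preserved by $\sigma$ up to sign. Let $\phi_1,...,\phi_p$ be its negative members, and put:
$$
I^- = (\phi_1,...,\phi_p), \qquad I^+ = \sigma(I^-)
$$
The $\xi$--fixed locus of $\CU$ is the variety $S$ of degree $d$ cycles on $\BA^2$ with center of mass 0. The zero set of $I^-$ consists of the points whose limit under $\xi$ exists, and is a cycle on the line $y=0$. The zero set of $I^- + I^+$ is the vertex of the cone $\CU$. \\

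\begin{proposition}
\label{prop:duality}

The heights in $H^\bullet_{I^-}(C)$ are bounded below, and finitely many $\beta$ occur in each height. For each $\beta$, the charges are bounded below, and each charge occurs with finite multiplicity. The Euler characteristic of $H^\bullet_{I^-}(C)$ is the character of $C$, expanded first in $|u_1| \ll ... \ll |u_r|$ and then in $|q_L| \ll 1$. Finally, the cup product:
\begin{equation}
\label{eqn:pairing}
H^i_{I^-}(C) \otimes H^{2n-i}_{I^+}(C^\vee) \longrightarrow H^{2n}_{I^-+I^+}(R) \xrightarrow{\Res} \BC
\end{equation}
is a perfect pairing of graded pieces, where $\Res$ is the residue against $\Omega$. \\

\end{proposition}

\begin{proof} The ring $R$ is finite over the polynomial ring $\mathsf{P}$ on the symbols $\phi_i, \sigma(\phi_i)$. The local cohomology of $\mathsf{P}$ along $I^-$ lies in degree $p$. It has a basis of monomials with negative exponents of the $\phi_i$ and non-negative exponents of the $\sigma(\phi_i)$, and the opposite holds along $I^+$. Therefore, all the assertions hold for $\mathsf{P}$ and $\mathbb{D}\mathsf{P}$. They follow for $C$ and $\mathbb{D}C$ by taking a finite graded free resolution over $\mathsf{P}$.

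\end{proof}

\subsection{} We define:
\begin{equation}
\label{eqn:h}
\CH = H^n_{I^-}(C) = \bigoplus_\beta \CH_\beta
\end{equation}
with both weight and parity shifted up by $n$. The ring $R$ acts on $\CH$, and so does $\fsl_2$, because derivations act on \v{C}ech complexes. The following elements and ideals of the height 0 subring $R^0 \subset R$ will be important:
$$
\eta = \sum_{a=1}^r \xi_a (BA)_{aa}, \qquad \nu = \tr XY
$$
$$
\fx = (\tr X^2,...,\tr X^d), \qquad \fy = (\tr Y^2,...,\tr Y^d)
$$
From now on, gr refers to the monodromy filtration of $\eta$. The actions of $R$ and $\fsl_2$ descend to level-preserving actions on $\gr \CH$. They commute with the operator of level 2 induced by $\eta$, which we still denote by $\eta$. \\

\begin{proposition}
\label{prop:finite}

We have $H^i_{I^-}(C) = 0$ for $i \neq n$. For every $\beta$, the operator $\eta$ is nilpotent on $\CH_\beta$, and the spaces:
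$$
H^i_{\fx}(\gr \CH_\beta)
$$
have weights bounded above and finite-dimensional weight spaces. \\

\end{proposition}

\begin{proof} By \cite{AB}, applied to the perversity $-\lceil \frac {\dim}2 \rceil$, the bounded complexes $\Phi$ of graded $R^0$--modules with finitely generated cohomology such that:
\begin{equation}
\label{eqn:perverse}
\dim \supp H^i(\Phi) \leq -2i, \qquad \dim \supp H^i(\mathbb{D}\Phi) \leq 1-2i \qquad \forall i
\end{equation}
form the heart $\CP$ of a $t$--structure; the same holds without the grading. The variety $S \subset \Spec R^0$ is stratified by partitions of $d$, and the strata have even dimension. Call $\Phi \in \CP$ constructible if all the supports in \eqref{eqn:perverse} are unions of strata of $S$. In this case, both dimensions are at most $-2i$. \\

\noindent We claim that $R\Gamma_\fy(\Phi)$ lies in degree 0 if $\Phi$ is constructible. The support of $H^i(\Phi)$ maps to a subset of dimension $\leq -i$ in $\Spec \BC[\tr Y^2,...,\tr Y^d]$, so there is no cohomology in positive degrees. Now suppose that $H^i_t(\Phi_t) \neq 0$ for some scheme-theoretic point $t$ in the zero set of $\fy$. By local duality, $t$ lies in the support of $H^{-i-\dim t}(\mathbb{D}\Phi)$, hence in a stratum of dimension $\leq 2(i+\dim t)$. The zero set of $\fy$ is half-dimensional in each stratum, so $i \geq 0$. This proves the claim. \\

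\noindent Let $\CM^+ \subset \CM$ be the attracting set of $\xi$, and consider:
$$
\Phi_\beta = R\Gamma_{\CM^+}(\CM,\CE)_\beta[n]
$$
By Proposition \ref{prop:vanishing}, we have $R\Gamma_\fy(\Phi_\beta) = R\Gamma_{I^-}(C)_\beta[n]$. The components $\CM'$ of the $\xi$--fixed locus are products of $r$ Hilbert schemes of points, with the center of mass fixed. They have dimension $2(d-1)$, and the maps $\pi : \CM' \rightarrow S$ are semismall. The set $\CM^+$ is filtered by their attracting manifolds, which are affine bundles over the $\CM'$ and have codimension $(r-1)d$. \\

\noindent The local cohomology sheaf of $\CE$ along such a manifold is filtered by the bundles $\CE \otimes \Sym^i \CN \otimes \det \CN$, where $\CN$ is the normal bundle. Filter these further by the order of vanishing along $\CM'$. Both $\CN$ and the fiber coordinates have positive heights, so only finitely many pieces contribute to a given $\beta$. Thus $\Phi_\beta$ is a finite iterated extension of complexes:
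$$
R\pi_* \CW [d-1], \qquad \CW \text{ a vector bundle on } \CM'
$$
The dual of such a complex has the same form, so semismallness gives $\Phi_\beta \in \CP$. Moreover, $\Phi_\beta$ is supported on $S$, and $\eta$ is nilpotent on it because $\eta|_S = 0$. \\

\noindent For any polynomial $g$, the maps $Y \mapsto Y + g(X)$ and $X \mapsto X+g(Y)$, followed by removing the trace, are automorphisms of $(R,C)$ which preserve $\beta$ and $\eta$. By Lagrange interpolation, they generate a group which is transitive on each stratum of $S$. This group preserves the monodromy filtration of $\Phi_\beta$ in $\CP$, once the grading is forgotten. Hence all terms and graded pieces of this filtration are constructible. The claim above now implies the vanishing statement, as well as:
$$
\gr \CH_\beta = R\Gamma_\fy(\gr \Phi_\beta)
$$
The ideal $\fx+\fy$ cuts out the vertex of $S$, so $H^i_\fx(\gr \CH_\beta) = H^i_\fm(\gr \Phi_\beta)$ for the graded maximal ideal $\fm \subset R^0$. The latter is an Artinian graded module, so it has the required properties.

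\end{proof}

\section{The Hodge-Riemann relations}
\label{sec:hr}

\subsection{} By Proposition \ref{prop:duality}, the following sesquilinear form on $\CH$ is non-degenerate for any non-zero constant:
\begin{equation}
\label{eqn:form}
(v,v') = \text{constant} \cdot \Res(v \cup \sigma(v'))
\end{equation}
It pairs weight $w$ with weight $-w$, since $\Omega$ has weight $2n$. Pieces with different $\beta$ or charge are orthogonal. The Lie algebra $\mathfrak{su}(2)$ acts by skew operators, and the adjoint of $\phi \in R$ is $\sigma^{-1}(\phi)$. In particular, $\eta$, $\nu$ and $\nu' = \frac 12 \tr(Y^2-X^2)$ are skew. \\

\noindent Choose $\e_0>0$ so small that $\text{height} + \e \cdot \text{charge}$ is negative on $\phi_1,...,\phi_p$ whenever $0 < \e \leq \e_0$. \\

\begin{theorem}
\label{thm:hr}

For a suitable constant, which is independent of $\e$, the form \eqref{eqn:form} makes $\CH$ into a Lefschetz module polarized by $L = \eta + \e \nu$, for all $0 < \e \leq \e_0$. \\

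\end{theorem}

\noindent The unit quaternions $Sp(1)$ act on the cone $\CU$, and the idea is that $L$ is the raising operator of this action on harmonic forms. To avoid analysis on a singular space, we work on a small sphere of smooth deformations of $\CU$, which are permuted by $Sp(1)$. \\

\subsection{} Choose unitary coordinates $(a_i,b_i)$ on $M$ in which $j(a,b) = (\bar{b},-\bar{a})$. The $a_i$ are the coordinates of $X$ and $A$, and we let $t_i$ be the value of $\text{height} + \e \cdot \text{charge}$ on $a_i$. Then $L = \sum t_i a_ib_i$, and we put:
$$
h = \frac 12 \sum_i t_i \left(|a_i|^2-|b_i|^2 \right), \qquad \se = \sum_i \left( a_i \frac {\partial}{\partial \bar{b}_i} - b_i \frac {\partial}{\partial \bar{a}_i} \right)
$$
For the action of $Sp(1)$ on functions, the weight is the Cartan element, $\se$ is the raising operator, and composition with $j^{-1}$ is the Weyl element $\sj = \exp(\frac \pi 2 (\se - \se^*))$. Note that $\se$ annihilates holomorphic functions, commutes with $\partial/\partial \bar{a}_i$ and $\partial/\partial \bar{b}_i$, and satisfies:
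\begin{equation}
\label{eqn:key}
\se(\exp(-h)) = L \exp(-h)
\end{equation}
For $\zeta = (\zeta_\BR,\tau) \in \BR \oplus \BC$, consider the level set:
$$
M_\zeta = \Big\{ \mu = \tau \cdot \text{Id}, \quad [X,X^\dagger]+[Y,Y^\dagger]+AA^\dagger-B^\dagger B = 2\zeta_\BR \cdot \text{Id} \Big\} \subset M
$$
The group $Sp(1)$ permutes these sets by rotating $\zeta$. If $\zeta \neq 0$, then $\CM_\zeta = M_\zeta/U(d)$ is a complete hyperk\"ahler manifold. It is isomorphic to $\mu^{-1}(\tau)/GL_d$ if $\tau \neq 0$, and it is a resolution of $\CU$ if $\tau = 0$. The quotient $M_0/U(d)$ is homeomorphic to $\CU$ (\cite{Nak}). \\

\noindent The representation $E_d$ gives a unitary bundle $\CE$ on $\CM_\zeta$, whose curvature is invariant under multiplication of tangent vectors by unit quaternions (\cite{GN}). Let $\CF$ be the same bundle, with $\db h - \partial h$ added to the connection. Up to an imaginary constant, this 1--form is dual to the triholomorphic Killing field with moment map $h$. Therefore, $\CF$ is compatible with the action of $Sp(1)$, and its curvature has the same invariance property. Multiplication by $\exp(-h)$ is a holomorphic isomorphism $\CE \cong \CF$. \\

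\noindent The tangent space of $\CM_\zeta$ at $m \in M_\zeta$ is the orthogonal complement in $M$ of the quaternionic span of $\mathfrak{u}(d) \cdot m$. This subspace is constant along the $Sp(1)$--orbit of $m$. Thus we may let $Sp(1)$ act on $\CF$--valued $(0,\bullet)$--forms by moving the base point only. For $0 < \delta \leq 1$, we obtain a unitary representation of $Sp(1)$ on:
\begin{equation}
\label{eqn:hilbert}
\int^\oplus_{|\zeta| = \delta} L^2 \left( \CM_\zeta, \wedge^{0,n} \otimes \CF \right)
\end{equation}
where the sphere has total measure 1. Let $\Pi$ be the orthogonal projection onto $\db$--harmonic forms in each fiber. By completeness, a closed $L^2$ form $\psi$ differs from $\Pi \psi$ by a limit of forms $\db \gamma$ with $\gamma$ compactly supported. Moreover, $\Pi \db \gamma = 0$ whenever $\gamma$ and $\db \gamma$ are in $L^2$. \\

\begin{proposition}
\label{prop:harmonic}

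The projection $\Pi$ commutes with $Sp(1)$. If $\psi,\psi'$ are fiberwise closed elements of \eqref{eqn:hilbert}, then:
\begin{equation}
\label{eqn:inner}
\langle \Pi \psi, \sj \Pi \psi' \rangle = c_n \int_{|\zeta| = \delta} \int_{\CM_\zeta} \psi \wedge \overline{(j^{-1})^*\psi'} \wedge \Omega
\end{equation}
for a constant $c_n \neq 0$ that depends only on $n$. \\

\end{proposition}

\begin{proof} Since the canonical bundle is flat, the Lichnerowicz formula writes the Dolbeault Laplacian as a multiple of $\nabla^*\nabla + \text{curv}(\CF)$. The curvature lies in $\mathfrak{sp}(n) \otimes \End \CF$, and acts through the natural representation of $\mathfrak{sp}(n)$ on $\wedge^{0,\bullet}$. Both terms commute with our $Sp(1)$ action, which proves the first statement. They also commute with multiplication by $\bar{\omega}$. \\

\noindent Let $\theta$ be the restriction of $\frac 12 \sum (a_i db_i - b_i da_i)$ to the tangent spaces of $\CM_\zeta$. The forms $d\theta$ and $\omega$ differ by a multiple of the curvature of $\det \CV$, which has type $(1,1)$, so $\partial \theta = \omega$. If $\psi$ is harmonic, we conclude that:
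$$
\bar{\omega} \wedge \psi = \lim_{t \rightarrow \infty} \db \left( \text{cut}(|m|/t) \cdot \bar{\theta} \wedge \psi \right)
$$
for a cutoff function equal to 1 near 0. The limit holds in $L^2$ because $|\theta| = O(|m|)$. The left-hand side is harmonic, so it vanishes. Thus harmonic $(0,n)$--forms take values in the kernel of $\bar{\omega}$, which is an irreducible representation of $Sp(n)$. By Schur's lemma, the pairing $(\alpha,\alpha') \mapsto \alpha \wedge \overline{\alpha' \circ j^{-1}} \wedge \Omega$ on this representation is a fixed non-zero multiple of the inner product times the volume form. This proves \eqref{eqn:inner} for harmonic forms. By Stokes' theorem, the right-hand side is unchanged when $\psi,\psi'$ are replaced by $\Pi\psi,\Pi\psi'$.

\end{proof}

\subsection{} Define $\widetilde{R}$ and $\widetilde{C}$ in the same way as $R$ and $C$, but from the variety $\{\mu = \tau \cdot \text{Id}\}$, where $\tau$ is now a variable of weight 2. They are flat over $\BC[\tau]$, and specialize to $R$ and $C$ at $\tau=0$. By Proposition \ref{prop:finite}, $\tau$ acts surjectively on $H^{n+1}_{I^-}(\widetilde{C})$. For fixed $\beta$ and charge, this is a finitely generated graded $\BC[\tau]$--module (as in Proposition \ref{prop:duality}), so it vanishes. Hence:
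$$
\CH = \widetilde{\CH}/\tau \widetilde{\CH}, \qquad \text{where} \qquad \widetilde{\CH} = H^n_{I^-}(\widetilde{C})
$$
and we pull back the form \eqref{eqn:form} to $\widetilde{\CH}$. We shift weights by $n$, as in \eqref{eqn:h}. \\

\begin{proposition}
\label{prop:forms}

There are weight-preserving linear maps $\Psi_\delta$ from $\widetilde{\CH}$ to the space \eqref{eqn:hilbert} such that $\se \Psi_\delta(v) = \Psi_\delta(Lv)$. For a suitable constant in \eqref{eqn:form} and fixed $v,v'$, we have as $\delta \rightarrow 0$:
$$
\|\Psi_\delta(v)\| = O(1), \qquad \|\Psi_\delta(\tau v)\| = O(\delta), \qquad \langle \Psi_\delta(v), \sj \Psi_\delta(v') \rangle = (v,v') + O(\delta)
$$

\end{proposition}

\begin{proof} Let $N = \{|\phi_1|,...,|\phi_p| \leq 2\} \subset M$. We first show that there are $c,c'>0$ with:
\begin{equation}
\label{eqn:gaussian}
h(m) \geq c|m|^2 - c' \qquad \text{for all } m \in N \cap M_\zeta, \ |\zeta| \leq 1
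\end{equation}
By homogeneity and compactness, it is enough to prove that $h(m)>0$ for every non-zero $m \in M_0$ at which the $\phi_i$ vanish. Let $m_s = (e^{st_i}a_i,e^{-st_i}b_i)$ and:
$$
g(s) = \inf_{\gamma \in GL_d} |\gamma \cdot m_s|^2
$$
By Kempf-Ness theory, $g$ is convex and $g(0) = |m|^2 > 0$. The image of $m_s$ in $\CU$ tends to the vertex as $s \rightarrow -\infty$, so $g(s) \rightarrow 0$. Hence $g$ has positive right derivative at 0. Since $g(s) \leq |m_s|^2 = g(0) + 4h(m)s + O(s^2)$, we obtain $h(m)>0$. \\

\noindent We also need the following bound, with a constant independent of $\zeta$:
\begin{equation}
\label{eqn:volume}
\text{vol} \left( \CM_\zeta \cap \{|m|^2 \leq t\} \right) \leq \text{constant} \cdot (|\zeta|+t)^{2n}
\end{equation}
After rotating and rescaling, we may assume that $\zeta = (1,0)$. Then $|m|^2$ is proportional to a proper moment map for a circle action with compact fixed locus. By the Duistermaat-Heckman theorem, the volume is a polynomial of degree $\leq 2n$ for $t \gg 0$. \\

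\noindent Choose a smooth function $\varrho$ equal to 0 on $[0,1]$ and to 1 on $[2,\infty)$, and put $\rho_i = \varrho(|\phi_i|) \prod_{i'<i} (1-\varrho(|\phi_{i'}|))$. Then $\sum \rho_i = 1$ outside $N$. To a \v{C}ech cochain with components $v_{i_1...i_n} \in \widetilde{C}[(\phi_{i_1}...\phi_{i_n})^{-1}]$, we associate the closed form:
$$
\alpha_v = \sum_{i_1<...<i_n} v_{i_1...i_n} \db \rho_{i_1} \wedge ... \wedge \db \rho_{i_n}
$$
on every $\CM_\zeta$. If $v$ is the coboundary of a cochain $v^*$, then:
\begin{equation}
\label{eqn:coboundary}
\alpha_v = \db \Big( \Big( \sum \rho_i - 1 \Big) \alpha_{v^*} \Big)
\end{equation}
A cocycle $v$ is a coboundary locally outside $N$, so $\alpha_v$ is supported in $N$. Up to a universal constant, it is the usual Dolbeault representative of the class $v$. The form $\alpha_v$ and its $Sp(1)$--derivatives have polynomial growth in $|m|$, uniformly in $\zeta$. By \eqref{eqn:gaussian} and \eqref{eqn:volume}, we may define:
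$$
\Psi_\delta(v) = \Pi \left( \exp(-h) \alpha_v \right)
$$
and the two norm estimates hold. By \eqref{eqn:coboundary}, $\Psi_\delta(v)$ only depends on the class of $v$. The coefficients of each $\db \rho_i$ have weight 1, which matches the shift by $n$ in \eqref{eqn:h}. \\

\noindent Since $\se$ annihilates $v_{i_1...i_n}$ and commutes with $\db$, we have $\se \alpha_v = \db \gamma_v$. Here $\gamma_v$ is obtained from the formula for $\alpha_v$ by applying the odd derivation $\db \rho_i \mapsto \se(\rho_i)$. Outside $N$ we have $\sum \db \rho_i = 0$ and $\sum \se(\rho_i) = 0$, so $\gamma_v$ is supported in $N$ for the same reason as $\alpha_v$. Together with \eqref{eqn:key}, this gives $\se\Psi_\delta(v) = \Psi_\delta(Lv)$. \\

\noindent It remains to evaluate \eqref{eqn:inner}. The exponentials cancel, because $h \circ j^{-1} = -h$. What is left is the integral against $\Omega$ of a compactly supported form which represents $v \cup \sigma(v')$, up to a universal constant. Choose $z_1,...,z_{2n} \in I^-+I^+ \subset \widetilde{R}$, homogeneous for the weight, which form a system of parameters for $R$. Then $\widetilde{R}$ is finite and free over $\BC[z_1,...,z_{2n},\tau]$, and $v \cup \sigma(v')$ maps to a class $\phi/(z_1...z_{2n})^s$ in the local cohomology of $\widetilde{R}$ along the $z_i$. The integral over $\CM_\zeta$ is therefore a universal multiple of:
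\begin{equation}
\label{eqn:residue}
\underset{z_1 = ... = z_{2n} = 0}{\Res} \ \frac {\text{Trace}(\phi\Omega)}{(z_1...z_{2n})^s}
\end{equation}
where the trace is taken along the proper, generically finite map $\CM_\zeta \rightarrow \BA^{2n}$. The coefficient of this trace is a rational function of $(z_1,...,z_{2n},\tau)$ which is regular for every fixed $\tau$, so it is a polynomial. Hence \eqref{eqn:residue} is a polynomial in $\tau$, whose value at 0 is $\Res(v \cup \sigma(v'))$. This proves the last estimate.

\end{proof}

\begin{proof} \emph{of Theorem \ref{thm:hr}:} The symmetry of the form follows from Proposition \ref{prop:forms}, because $\sj$ is unitary and $\sj^2 = (-1)^w$ in weight $w$. Now take $v \in \CH$ of weight $-w \leq 0$ with $L^{w+1}v = 0$. Lift it to $\widetilde{\CH}$, and write:
$$
\Psi_\delta(v) = \psi_0 + \psi_1
$$
where $\psi_0$ has spin $\frac w2$ under $Sp(1)$, and $\psi_1$ only involves higher spins. The lift of $L^{w+1}v$ is a multiple of $\tau$, so:
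$$
\|\psi_1\| \leq \|\se^w \psi_1\| \leq \|\se^{w+1}\psi_1\| = \|\Psi_\delta(L^{w+1}v)\| = O(\delta)
$$
As $\psi_0$ is a lowest weight vector, we have $\se^w \psi_0 = w! \cdot \sj \psi_0$, and therefore:
$$
(L^wv,v) = \langle \se^w \Psi_\delta(v), \sj \Psi_\delta(v) \rangle + O(\delta) = w! \|\psi_0\|^2 + O(\delta)
$$
Thus $(L^wv,v) \geq 0$. If equality holds, then $\|\Psi_\delta(v)\| \rightarrow 0$, so $v$ is orthogonal to all of $\CH$, and $v=0$. In particular, $L^w$ is injective in weight $-w$. It is bijective because, for fixed $\beta$ and charge, the weight spaces $\pm w$ are finite-dimensional and dual to each other.

\end{proof}

\section{The BPS spaces}
\label{sec:bps}

\subsection{} We may now define the representations in Theorem \ref{thm:main}:
\begin{equation}
\label{eqn:bps}
\BPS_\beta = H^0_\fx(\gr \CH_\beta)
\end{equation}
We write $\BPS_d$ for the direct sum of these spaces over all $\beta$ with instanton number $d$. \\

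\begin{proposition}
\label{prop:pure}

The space $\BPS_\beta$ is finite-dimensional, and its weight grading coincides with its level grading. There is a graded decomposition:
\begin{equation}
\label{eqn:split}
\gr \CH = \BPS_d \oplus \CG'
\end{equation}
preserved by $R$ and $\fsl_2$, such that $H^0_\fx(\CG') = 0$ and $\fy \CG' = \CG'$. \\

\end{proposition}

\begin{proof} Apply Theorem \ref{thm:hr} and Proposition \ref{prop:descent} to each charge separately. We find that $\nu$ polarizes every $P^\ell \subset \gr \CH_\beta$. Let $T = P^\ell \cap \BPS_\beta$, and suppose that $T \neq 0$. By Proposition \ref{prop:finite}, $T$ has a top weight space, which is finite-dimensional. This space is preserved by $\fsl_2$ and annihilated by $\nu$ and $\nu'$. Proposition \ref{prop:rotation} applies with $L = \nu$, $L' = \nu'$ and $K \in \mathfrak{su}(2)$ a generator of the real rotations of $(X,Y)$. Thus $T$ has no positive shifted weights. It has no negative ones either, because $\nu^w$ preserves $T$ and is injective in shifted weight $-w$. \\

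\noindent Therefore, $T$ lies in weight $-\ell$, which proves the first statement. Moreover, $T$ is primitive for $\nu$, so $(\eta^\ell v,v')$ is positive definite on $T$. Hence the form induced on $\gr \CH$ is non-degenerate on $\BPS_d$, and we let $\CG'$ be the orthogonal complement. It has no $\fx$--torsion by construction. Since $\sigma$ exchanges $\fx$ and $\fy$, any vector of $\CG'$ orthogonal to $\fy\CG'$ is annihilated by $\fx$, and so vanishes. The pieces of fixed $\beta$ and charge are finite-dimensional, so $\fy\CG' = \CG'$.

\end{proof}

\noindent Since weight equals level, the operator $\eta$ and the weight extend uniquely to an action of $\fsl_2$ on $\BPS_\beta$, which commutes with the $\fsl_2$ of the plane. This is the action of $SL_2 \times SL_2$ in Theorem \ref{thm:main}. For the same reason, the level-preserving action of any element of $R$ of positive weight on $\BPS_d$ is zero. Finally, note that the transformation $(X,Y,A,B) \mapsto (X,Y,-A,-B)$ is the action of $-1 \in GL_d$. Therefore:
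\begin{equation}
\label{eqn:parity}
\text{parity} \equiv \text{charge} + \text{weight} \equiv 2j_L+2j_R \quad \text{mod } 2
\end{equation}

\subsection{} \label{sub:factorization} We now restore the center of mass and let $d$ vary. Let $\fL_d \subset \CU_d$ be the set of points whose limit under $\xi$ is a cycle on the line $y=0$, and put:
$$
\CH_d = H^{rd}_{\fL_d}(C_d) = \sH \otimes \CH, \qquad \CG_d = \gr \CH_d, \qquad \CT_d = \sH \otimes \BPS_d
$$
where $\sH = \BC[x] \otimes y^{-1}\BC[y^{-1}]$ has weight and parity shifted up by 1, and $\CH_0 = \BC$. The eigenvalues of $X$ give a map from $\CU_d$ to $\BA^{(d)} = \Sym^d \BA^1$. The submodule $\CT_d \subset \CG_d$ consists of the sections supported on the small diagonal of $\BA^{(d)}$. \\

\noindent For $d = d_1+...+d_s$, consider the \'etale map from the set of pairwise disjoint divisors:
\begin{equation}
\label{eqn:disjoint}
\left( \BA^{(d_1)} \times ... \times \BA^{(d_s)} \right)_{\text{disj}} \longrightarrow \BA^{(d)}
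\end{equation}
After this base change, $X$ can be made block diagonal. The off-diagonal blocks of $Y$ are then uniquely determined by:
\begin{equation}
\label{eqn:blocks}
X_iY_{ii'} - Y_{ii'}X_{i'} = -A_iB_{i'}
\end{equation}
while the diagonal blocks satisfy $\mu = 0$. This identifies the pull-back of $(R_d,C_d)$ with the restriction of $(\bigotimes R_{d_i}, \bigotimes C_{d_i})$. It sends $\fL_d$ to $\prod \fL_{d_i}$ and $\eta$ to the sum of the $\eta$'s. By the K\"unneth formula, we obtain \textbf{factorization} isomorphisms:
\begin{equation}
\label{eqn:factorization}
\CG_d|_{\text{disj}} \cong \left( \CG_{d_1} \otimes ... \otimes \CG_{d_s} \right)|_{\text{disj}}
\end{equation}
They are associative, and commutative with the signs prescribed by parity. \\

\noindent The symmetric superalgebra on $\bigoplus_{d \geq 1} \CT_d$ has factorization isomorphisms of the same kind. Its degree $d$ part is:
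$$
\CS_d = \bigoplus_{\lambda \vdash d} \CS_\lambda, \qquad \CS_\lambda = \left( \CT_{\lambda_1} \otimes ... \otimes \CT_{\lambda_s} \right)^{\text{Aut}(\lambda)}
$$
where $R_d$ acts on $\CS_\lambda$ by evaluation at the cycle $\sum \lambda_i [(x_i,y_i)]$. The Lie algebra $\fsl_2 \ltimes \BC^2$ of affine symplectic transformations of the plane acts on both $\CG_d$ and $\CS_d$. \\

\begin{proof} \emph{of Theorem \ref{thm:main}:} By Propositions \ref{prop:vanishing}, \ref{prop:duality} and \ref{prop:finite}, the supercharacter of $\bigoplus_d \CG_d$ is the expansion of $Z$. The supercharacter of $\sH$ is the expansion of $\frac {q_R}{(1-q_1)(1-q_2)}$. In view of \eqref{eqn:parity}, formula \eqref{eqn:gv} follows from \eqref{eqn:fock}. We will prove \eqref{eqn:fock} by constructing graded isomorphisms of $R_d$--modules:
$$
\Theta_d : \CG_d \longrightarrow \CS_d
$$
which respect factorization, and are the identity on $\CT_d$. We use induction on $d$. For $d=1$, both sides are equal to $\CT_1$. \\

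\noindent Let $U \subset \BA^{(d)}$ be the complement of the small diagonal. It is covered by the maps \eqref{eqn:disjoint} with $d_1,...,d_s < d$. The tensor products of the $\Theta_{d_i}$ agree on overlaps, so they descend to an $R_d$--linear graded isomorphism:
$$
\Theta : \CG_d|_U \longrightarrow \CS_d|_U
$$

\begin{claim}
\label{claim:equivariant}

The isomorphism $\Theta$ commutes with $\fsl_2 \ltimes \BC^2$. \\

\end{claim}

\noindent We postpone the proof of the Claim, and use it to extend $\Theta$ over the small diagonal. By \eqref{eqn:split}, and by separating the center of mass in $\CS_\lambda$, we may write:
$$
\CG_d = \CT_d \oplus (\sH \otimes \CG'), \qquad \CS_d = \CT_d \oplus (\sH \otimes \CS')
$$
Each of the modules $\CN = \CG',\CS'$ has the following properties for every $\beta$: \\

\begin{enumerate}
\item $H^0_\fx(\CN_\beta) = 0$, and $H^1_\fx(\CN_\beta)$ has finite-dimensional weight spaces;
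\item $\fy \CN_\beta = \CN_\beta$;
\item the charges in $\CN_\beta$ are bounded below. \\
\end{enumerate}

\noindent For $\CG'$, this is contained in Propositions \ref{prop:duality}, \ref{prop:finite} and \ref{prop:pure}. The module $\CS'_\beta$ is a direct summand of a finite sum of copies of $H^{s-1}_\fy(\BC[\BA^{2s-2}])$ with $s \geq 2$, up to shifts of the gradings, and these clearly have all three properties. \\

\noindent Since $\Theta$ commutes with translations and with the coordinates of the center of mass, we may cancel the factor $\sH$. By property (1), $\Theta$ then realizes $\CG'$ and $\CS'$ inside a common module $\Gamma$, namely their sections away from the zero set of $\fx$. They are graded submodules for both $R$ and $\fsl_2$, with $\Gamma/\CG' = H^1_\fx(\CG')$ and $\Gamma/\CS' = H^1_\fx(\CS')$. \\

\noindent Let $\CW$ be the image of $\CG'_\beta$ in $\Gamma/\CS'$. By (1), $\CW$ is a sum of finite-dimensional $\fsl_2$--modules. By (3) its charges are bounded below, so they are also bounded above. By (2), $\CW$ is spanned by the images of the operators $\tr Y^i$, which strictly lower the charge. Hence $\CW = 0$, which means that $\CG' \subset \CS'$. The same argument gives $\CS' \subset \CG'$. Thus $\Theta$ restricts to an isomorphism $\CG' \cong \CS'$. We define $\Theta_d$ by tensoring it with $\sH$ and adding the identity of $\CT_d$, which completes the induction. \\

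\begin{proof} \emph{of Claim \ref{claim:equivariant}:} For $\partial \in \fsl_2 \ltimes \BC^2$, the operator $D = \Theta \partial \Theta^{-1} - \partial$ on $\CS_d|_U$ is $R_d$--linear. We first show that it has no component $\CS_\lambda \rightarrow \CS_{\lambda'}$ with $\lambda \neq \lambda'$. If the stratum $\lambda'$ of $\BA^{(d)}$ is not in the closure of the stratum $\lambda$, then some symmetric polynomial in the $x$--coordinates is zero on $\CS_\lambda$ and injective on $\CS_{\lambda'}$. Otherwise, some symmetric polynomial in the $y$--coordinates is surjective on $\CS_\lambda$ and zero on $\CS_{\lambda'}$. In either case the component vanishes. \\

\noindent Now fix $\lambda$ with $s \geq 2$ parts. The module $\CS_\lambda$ embeds in its pull-back under \eqref{eqn:disjoint} for $(d_1,...,d_s) = \lambda$, which is $(\bigotimes \CT_{\lambda_i})|_{\text{disj}}$. There, $\Theta$ is given by \eqref{eqn:factorization}. So it is enough to show that $\partial$ agrees on this submodule with the sum $\partial_1+...+\partial_s$ of its actions on the factors. This is immediate for translations, for the charge, and for the shear $Y \mapsto Y+tX$, since they keep $X$ block diagonal. \\

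\noindent Let $\partial$ generate the remaining shear $X \mapsto X+tY$. To keep $X$ block diagonal, we must add the infinitesimal gauge transformation by a block off-diagonal matrix $G$ with $[G,X] = -Y_{\text{off}}$. By \eqref{eqn:blocks}, the entries of $Y_{\text{off}}$ and $G$ are bilinear in $A$ and $B$, with coefficients which are polynomials in $X$ divided by resultants of the blocks $X_i$. The difference $\partial - \sum \partial_i$ consists of the vector field:
$$
\dot{Y}_{ii} = [G,Y_{\text{off}}]_{ii}, \qquad \dot{A} = GA, \qquad \dot{B} = -BG
$$
together with the action of $G$ on $E_d$. Multiply it by a power of the resultants to clear denominators. The result is a derivation of $\bigotimes C_{\lambda_i}$ which commutes with $\eta$. \\

\noindent Decompose this derivation according to the transverse weight, in which the centers of mass $x_i,y_i$ have degree 0 and all the other coordinates have degree 1. The formulas above show that every component has transverse weight at least 2. Every component commutes with $\eta$, because $\eta$ is homogeneous. It therefore acts on $\bigotimes \CG_{\lambda_i}$ preserving the level. Being a derivation, it also preserves the submodule $\bigotimes \CT_{\lambda_i}$ of sections supported on the product of the small diagonals. On this submodule, transverse weight equals level by Proposition \ref{prop:pure}. Hence every component acts on it by zero, and so $D=0$.

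\end{proof}

\end{proof}

\end{document}
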